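\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\RG}{\mathbf{R}\Gamma_{\mathfrak{m}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{On the total Betti number of a nilpotent Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for each $s$ there is a constant $c_s>1$ such that every $s$-step nilpotent Lie algebra of dimension $n$ has total Betti number at least $c_s^{\,n}$. For suitably graded algebras this follows from work of Deninger and Singhof. Without a grading, the best general bound known to us for $s\geq 3$ was Dixmier's, which is linear in $n$. The same argument shows that a rationally elliptic space whose homotopy groups lie in a fixed range of degrees has total Betti number exponential in its homotopy rank. In particular, such spaces satisfy the Hilali conjecture once that rank is large.
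\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
This paper concerns the question of how small the cohomology of a nilpotent Lie algebra can be. If $\fn$ is such an algebra, of dimension $n$, we write
\[
h(\fn)=\sum_i\dim H^i(\fn)
\]
for its total Betti number with trivial coefficients, and we use the same notation for cochain complexes and (with rational coefficients) for spaces. By Nomizu's theorem \cite{nomizu}, the total Betti number of a compact nilmanifold is that of its Lie algebra. The Chevalley--Eilenberg complex gives $h(\fn)\leq 2^n$, and in 1955 Dixmier \cite{dixmier} proved that $h(\fn)\geq 2n$.

Deninger and Singhof \cite{DS} found that much more is true when $\fn$ is graded: their estimate is exponential in $n$ as long as the weights of the grading are positive and bounded. It applies to every two-step algebra, and the two-step case has been studied further in \cite{CJ,tirao}. From three steps on, however, a nilpotent Lie algebra need not have any nontrivial grading \cite{DL}. This leaves the question whether exponential growth is a consequence of the grading or only of the bound on the number of steps. We show that the bound on the number of steps is enough.

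Two conjectures in rational homotopy theory are closely related. The toral rank conjecture of Halperin \cite{halperin} predicts that $h(X)\geq 2^r$ if an $r$-dimensional torus acts almost freely on a finite complex $X$. The conjecture of Hilali \cite{hilali} predicts that $h(X)\geq \dim\pi_*(X)\otimes\Q$ if $X$ is simply connected and {\it rationally elliptic}, which means that its rational cohomology and homotopy are both finite dimensional. We prove neither conjecture in general, but we obtain a range of cases of each.

\subsection{Statement of results}
Let $\fn=\gamma_1\supset\gamma_2\supset\cdots$ be the lower central series. We call $\fn$ {\it $s$-step} if $\gamma_{s+1}=0$. The {\it derived length} $\ell$ is the number of nonzero terms in the derived series. Since the $i$th derived algebra lies in $\gamma_{2^i}$, we have $\ell\leq 2^{\ell-1}\leq s$.

\begin{theorem}\label{mainthm}
Let $\fn$ be an $s$-step nilpotent Lie algebra of dimension $n\geq 1$ and derived length $\ell$, over any field. Then
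\[
h(\fn)\ \geq\ \exp\left(\frac{n}{(4\ell s)^{4^\ell}}\right).
\]
In particular $h(\fn)\geq c_s^{\,n}$, where $c_s=\exp\bigl((2s)^{-8s^2}\bigr)>1$.
\end{theorem}

We make two comments on the statement. First, the base $c_s$ must depend on $s$. In characteristic zero the strictly upper triangular matrices of size $s+1$ form an $s$-step algebra of dimension $s(s+1)/2$ whose total Betti number is only $(s+1)!$, by Kostant's theorem \cite{kostant}.

Second, our constants are very small, and the theorem improves on Dixmier's bound only when $n$ is large compared with $s$. For three-step algebras we obtain $h(\fn)\geq e^{n/25000}$ in section \ref{warmupsec}. For fixed derived length the dependence on $s$ is polynomial. When $s$ is comparable to $n$, as it is for filiform algebras, the theorem gives nothing new.

By Nomizu's theorem we have:

\begin{corollary}
A compact $s$-step nilmanifold of dimension $n$ has total Betti number at least $c_s^{\,n}$. It therefore satisfies the toral rank inequality for every torus of dimension at most $n\log_2 c_s$.
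\end{corollary}

For a simply connected space, the degrees of the homotopy groups of the loop space take the place of the lower central series.

\begin{theorem}\label{ellthm}
Let $X$ be a simply connected rationally elliptic space, and put $n=\dim\pi_*(X)\otimes\Q$. Suppose that $a$ and $s$ are positive integers such that $\pi_i(\Omega X)\otimes\Q=0$ unless $a\leq i\leq sa$. Then
\[
h(X)\ \geq\ \exp\left(\frac{n}{(24s^2)^{16s^4}}\right).
\]
\end{theorem}

No assumption is made on the differential of the minimal model. Taking $a=1$, the theorem applies to all elliptic spaces with no rational homotopy above degree $s+1$. These have formal dimension $m\leq (s+1)n$, so $h(X)$ is bounded below by an exponential function of $m$. This complements the upper bound $h(X)\leq 2^m$ valid for all elliptic spaces (see \cite{FOT}).

Amann \cite{amann} proposed studying the ratio $n/h(X)$ asymptotically in families of elliptic spaces, and treated two-stage spaces. Theorem \ref{ellthm} gives:

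\begin{corollary}
For fixed $s$, the ratio $n/h(X)$ tends to zero exponentially as $n\to\infty$, uniformly over the spaces in Theorem \ref{ellthm}. In particular the Hilali conjecture holds for these spaces once $n$ exceeds a bound depending only on $s$.
\end{corollary}

\subsection{Comparison to the graded case and to free complexes}
If $\fn=\fn_1\oplus\cdots\oplus\fn_s$ is graded, the Chevalley--Eilenberg complex splits according to weight. Deninger and Singhof take the Euler characteristic of each summand, which gives
\[
h(\fn)\ \geq\ \max_{|z|=1}\ \prod_{j=1}^s|1-z^j|^{\dim\fn_j}.
\]
Multiplying over the primitive $2^m$th roots of unity, where $2^{m-1}\leq s<2^m$, one finds $h(\fn)\geq 2^{n/s}$. This is far better than our bound when it applies. It does not help with general $\fn$, because the spectral sequence of the lower central series gives $h(\fn)\leq h(\gr\fn)$, an inequality in the wrong direction.

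Our proof uses commutative algebra in place of Euler characteristics. An abelian quotient of $\fn$ of dimension $r$ determines a free complex over a polynomial ring in $r$ variables, whose homology has finite length and whose minimal model at the origin has rank $h(\fn)$. Such a complex has rank at least $2^r$ if it resolves a module and the characteristic is not $2$, by Walker \cite{walker}, and in all cases in characteristic $2$, by VandeBogert \cite{vdb}. In general the bound fails. In characteristic zero the Lefschetz decomposition of the exterior algebra shows that the Heisenberg algebra of dimension $2m+1$ has total Betti number $\binom{2m+2}{m+1}$, which is less than $2^{2m}$ for $m\geq4$. The same calculation underlies the examples of Iyengar and Walker \cite{IW}, who ask whether some weaker exponential bound holds for all such complexes.

We do not answer their question. We prove an exponential bound under an additional hypothesis (Proposition \ref{keyprop}), and the bound on the number of steps is what provides that hypothesis. The proof tests the complex against the supernatural bundles of Eisenbud and Schreyer \cite{ES}. Pairing these bundles with free complexes is their idea; it was developed by Eisenbud and Erman \cite{EE}, and related methods were applied to ungraded complexes by Iyengar, Ma and Walker \cite{IMW}. The polynomial that selects the bundle is of the kind used by Kahn, Linial and Samorodnitsky \cite{KLS} for approximate inclusion--exclusion.

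\subsection{Organization}
Section \ref{twistsec} introduces twisted cohomology and bounds the growth of the total Betti number on passing to the derived algebra. Section \ref{techsec} shows that a large abelian quotient forces a large total Betti number. In section \ref{mainsec} we combine the two estimates to prove Theorems \ref{mainthm} and \ref{ellthm}.

\section{Twisted cohomology and abelian quotients}\label{twistsec}

We work over a field $\F$. A {\it cdga} is a connected, nonnegatively graded, graded-commutative differential algebra in which elements of odd degree have square zero.

Let $R=\F[x_1,\ldots,x_r]$ with its standard grading, and let $\fm=(x_1,\ldots,x_r)$. Let $P$ be the vector space with basis the monomials $y^\alpha$ in $y_1,\ldots,y_r$. We make $P$ an $R$-module by letting $x_i$ lower the exponent of $y_i$ by one, and act as zero if that exponent is zero. This is the injective hull of $\F=R/\fm$. The monomials of degree at most $w$ span a submodule $P_{\leq w}$ of dimension $\binom{r+w}{r}$. The complex
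\begin{equation}\label{koszul}
K=\Bigl(\Lambda(\theta_1,\ldots,\theta_r)\otimes P,\ \sum_i\theta_ix_i\Bigr)
\end{equation}
has cohomology $\F$, spanned by $1$. Indeed this is clear for $r=1$, and the general case is a tensor product. Thus $K$ is an injective resolution of $\F$.

Now let $A$ be a cdga with $h(A)<\infty$, and let $u_1,\ldots,u_r\in A$ be cocycles of odd degree. For a bounded complex $(M,\partial)$ of $R$-modules, give $A\otimes_\F M$ the differential
\[
D(b\otimes m)=db\otimes m+\sum_iu_ib\otimes x_im+(-1)^{|b|}\,b\otimes\partial m.
\]
We denote its cohomology, which is graded by $\Z/2$, by $\Phi(M)$. Note that $\Phi(\F)=H^*(A)$.

\begin{lemma}\label{functorlemma}
The functor $\Phi$ is defined on the bounded derived category of $R$-modules, and takes exact triangles to long exact sequences. If $H^*(M)$ is finite dimensional and is annihilated by a power of $\fm$, then
\[
\dim\Phi(M)\leq h(A)\cdot\dim H^*(M).
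\]
\end{lemma}

\begin{proof}
The functor $A\otimes-$ preserves short exact sequences, mapping cones and homotopies. A bounded acyclic complex has a finite filtration whose quotients are cones of identity maps, so $\Phi$ vanishes on it. This proves the first statement. A complex as in the second statement is built from $\dim H^*(M)$ shifted copies of $\F$ by exact triangles, and the inequality follows from the long exact sequences.
\end{proof}

For $z\in A\otimes P$, write $z_0\in A$ for the coefficient of the monomial $1$. If $z$ is a cocycle then $dz_0$ lies in the ideal $(u_1,\ldots,u_r)$, so $u_1\cdots u_rz_0$ is a cocycle of $A$. We say that $u_1,\ldots,u_r$ have {\it order at most $w$} if there is a cocycle $z\in A\otimes P_{\leq w}$ with
\[
[u_1\cdots u_r\,z_0]\neq 0\quad\mbox{in }H^*(A).
\]

Put $B=A/(u_1,\ldots,u_r)$. We will meet two situations, in each of which $w$ is a nonnegative integer.

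\begin{itemize}
\item[(L)] $A=\Lambda\fa^*$ is the Chevalley--Eilenberg complex of an $s$-step nilpotent Lie algebra $\fa$, the $u_i$ form a basis for the annihilator of $\fb=[\fa,\fa]$, and $w=s\dim\fb$. Here $B=\Lambda\fb^*$.
\item[(E)] $A=(\Lambda V,d)$ is a minimal Sullivan algebra over $\Q$ with $V=V^{\geq2}$ finite dimensional, and the $u_i$ are part of a basis of $V$. For some integer $a\geq1$ we have $|u_i|\geq a+1$ for all $i$ and $H^j(B)=0$ for $j>aw$.
\end{itemize}

\begin{proposition}\label{descentprop}
In either situation, the classes $u_1,\ldots,u_r$ have order at most $w$, and
\[
h(B)\leq\binom{r+w}{r}\,h(A).
\]
\end{proposition}

\begin{proof}
Setting $|y_i|=|u_i|-1$ makes $A\otimes P$ a $\Z$-graded complex. Let $\rho:A\otimes P\to B$ be the chain map sending $z$ to the image of $z_0$. We claim that the restriction of $\rho$ to $A\otimes P_{\leq w}$ is surjective on cohomology.

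In case (L), choose a basis of $\fa$ adapted to its lower central series, whose dual basis contains the $u_i$. Give weight $j$ to the dual of a basis vector in $\gamma_j\setminus\gamma_{j+1}$, give weight $1$ to each $y_i$, and extend additively to monomials. Since $[\gamma_i,\gamma_j]\subset\gamma_{i+j}$, the differential $d$ does not increase weight. The $u_i$ have weight $1$, so $D_0=\sum u_ix_i$ preserves weight. Hence the monomials of weight at most $w$ span a subcomplex $C\subset A\otimes P_{\leq w}$. Every monomial of $B$ has weight at most $w$. In case (E), let $C=A\otimes P$.

In both cases $C$ is finite dimensional in each degree. Filter $C$ and $B$ by word length, counting both the generators of $A$ and the $y_i$. The operator $d$ raises word length and $D_0$ preserves it. As a complex with differential $D_0$, the space $A\otimes P$ is the tensor product of \eqref{koszul} with the vector space $B$. Therefore $\rho:C\to B$ induces an isomorphism on the cohomology of the associated graded complexes, and so is a quasi-isomorphism. This proves the claim in case (L). In case (E) it remains to note that an element of $C$ of degree at most $aw$ lies in $A\otimes P_{\leq w}$, since $|y_i|\geq a$.

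The inequality now follows from Lemma \ref{functorlemma} applied to $P_{\leq w}$.

For the statement on the order, let $m$ be the largest degree in which $H^*(B)$ is nonzero, and choose a cocycle $z\in A\otimes P_{\leq w}$ of degree $m$ with $[\rho(z)]\neq0$. In case (L) we have $m=\dim\fb$, and $u_1\cdots u_rz_0$ is a nonzero form of top degree on $\fa$. It is not exact because $\fa$ is unimodular.

In case (E), let $A'=u_1\cdots u_rA$, a subcomplex isomorphic to a shift of $B$, and put $m'=m+\sum|u_i|$. The element $u_1\cdots u_rz_0$ represents a nonzero class in $H^{m'}(A')$. Filtering by powers of $(u_1,\ldots,u_r)$ shows that $A/A'$ is built from the complexes $\Lambda^j(u_1,\ldots,u_r)\otimes B$ with $j<r$. Since $|u_i|\geq3$, these have no cohomology above degree $m'-3$. Thus $H^{m'-1}(A/A')=0$, and $H^{m'}(A')\to H^{m'}(A)$ is injective.
\end{proof}

\section{Technical preliminaries}\label{techsec}

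By Lemma \ref{functorlemma}, we can bound $h(A)$ from below by finding a complex $M$ for which $\Phi(M)$ is much larger than $H^*(M)$. Our $M$ will be a truncation of the local cohomology of a graded module, and we begin by constructing that module.

\subsection{Digression on vector bundles}
The following is the construction of \cite{ES}, with direct sums inserted so as to allow roots that are not integers.

\begin{lemma}\label{bundlelemma}
Let $r\geq3$ and $L\geq1$ be integers, and let $1=a_1\leq\cdots\leq a_{r-1}=L$ be rational numbers. There are a graded $R$-module $E$ and a positive integer $Q$ such that
\begin{enumerate}
\item $E_j=0$ for $j<0$, and $\dim E_0=Q\prod_ia_i$;
\item $H^r_\fm(E)_j=0$ for $j\geq-L$;
\item $\sum_{p<r}\dim H^p_\fm(E)=Q\sum_{x=1}^L\prod_i|a_i-x|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a common denominator $q$ and write $a_i=b_i+v_i/q$ with $b_i,v_i$ integers and $0\leq v_i<q$. On $\PP^1$ let
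\[
\mathcal F_i=\OO(b_i-1)^{q-v_i}\oplus\OO(b_i)^{v_i}.
\]
Then $\chi(\mathcal F_i(j))=q(j+a_i)$. The degrees of the summands are consecutive integers, so no twist of $\mathcal F_i$ has both $H^0$ and $H^1$ nonzero.

Multiplication of linear binary forms defines a finite morphism $\varphi:(\PP^1)^{r-1}\to\PP^{r-1}$ with $\varphi^*\OO(1)=\OO(1,\ldots,1)$. Let $\mathcal E=\varphi_*(\mathcal F_1\boxtimes\cdots\boxtimes\mathcal F_{r-1})$ and $Q=q^{r-1}$. By the projection and K\"unneth formulas, the cohomology of $\mathcal E(j)$ has dimension $Q\prod_i|j+a_i|$ and is concentrated in degree $\#\{i:j+a_i<0\}$. It is therefore in degree $0$ for $j\geq0$, zero for $j=-1$, in a degree between $1$ and $r-2$ for $-L\leq j<-1$, and in degree $r-1$ for $j<-L$.

Put $E=\bigoplus_jH^0(\mathcal E(j))$. Then $H^0_\fm(E)=H^1_\fm(E)=0$ and $H^{p+1}_\fm(E)_j=H^p(\mathcal E(j))$ for $p\geq1$. The three assertions follow.
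\end{proof}

\subsection{Estimates}
We return to a cdga $A$ with $h(A)<\infty$ and odd cocycles $u_1,\ldots,u_r$. Recall that $\RG R\simeq P[-r]$, where the monomial $y^\alpha$ has internal degree $-r-|\alpha|$ in $H^r_\fm(R)$. Let
\[
\pi:P[-r]\simeq\RG R\longrightarrow R\longrightarrow\F
\]
be the natural morphism in the derived category. We suppress shifts when applying $\Phi$.

\begin{lemma}\label{pilemma}
For a cocycle $z\in A\otimes P$ of a single parity, the class $\Phi(\pi)[z]\in H^*(A)$ is a nonzero scalar multiple of $[u_1\cdots u_rz_0]$.
\end{lemma}

\begin{proof}
The cone of $\RG R\to R$ is a bounded complex of finite sums of localizations $R_f$ with $f\in\fm$. We have $\Ext_R^*(R_f,\F)=0$, since $f$ acts on it both invertibly and as zero. Hence $\pi\neq0$.

Using the injective resolution \eqref{koszul} and the identification $\Hom_R(P,P)=\F[[x_1,\ldots,x_r]]$, we see that $\Ext^r_R(P,\F)$ is one dimensional, spanned by the inclusion $\pi':P[-r]\to K$ of the top term. So $\pi$ is a nonzero multiple of $\pi'$.

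Now $A\otimes K=A\otimes\Lambda(\theta_1,\ldots,\theta_r)\otimes P$ has differential $d+\sum(u_i+\theta_i)x_i$. Define $\epsilon:A\otimes K\to A$ by taking the coefficient of $1\in P$ and substituting $-u_i$ for $\theta_i$. This is a chain map, and it is left inverse to the quasi-isomorphism $A\to A\otimes K$. Therefore $\Phi(\pi')[z]$ is represented by $\pm\epsilon(\theta_1\cdots\theta_rz)=\pm u_1\cdots u_rz_0$.
\end{proof}

\begin{proposition}\label{polyprop}
Suppose that $r\geq3$, that $u_1,\ldots,u_r$ have order at most $w$, and that $L\geq r+w$ is an integer. Let $T$ be a real polynomial of degree $r-1$ whose roots all lie in $[1,L]$ and include $1$ and $L$. Then
\[
|T(0)|\ \leq\ h(A)\sum_{x=1}^L|T(x)|.
\]
\end{proposition}

\begin{proof}
By continuity we may assume that the roots $a_i$ of $T$ are rational. Let $E$ be the module of Lemma \ref{bundlelemma}, and let $M$ be the truncation of $\RG E$ below degree $r$, so that there is an exact triangle
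\begin{equation}\label{triangle}
M\longrightarrow\RG E\longrightarrow H^r_\fm(E)[-r].
\end{equation}
Let $g$ be the composition $\RG E\to E\to E/E_{>0}=E_0$. Since $\fm$ acts trivially on this quotient, $\Phi(E_0)=H^*(A)\otimes E_0$. By hypothesis and Lemma \ref{pilemma}, there is a cocycle $z\in A\otimes P_{\leq w}$ for which $\mu=\Phi(\pi)[z]$ is nonzero.

Take $e\in E_0$, regarded as a homomorphism $R\to E$, and let $\zeta_e\in\Phi(\RG E)$ be the image of $[z]$ under the map induced by $\RG(e)$. Naturality of the transformation from $\RG$ to the identity gives
\[
\Phi(g)(\zeta_e)=\mu\otimes e.
\]
On the other hand, the image of $\zeta_e$ in $\Phi(H^r_\fm(E))$ is obtained by applying the degree-preserving homomorphism $H^r_\fm(e):P\to H^r_\fm(E)$ to $z$. The submodule $P_{\leq w}$ lies in internal degrees at least $-r-w\geq-L$, where $H^r_\fm(E)$ vanishes. So this image is zero, and by \eqref{triangle} the class $\zeta_e$ comes from $\Phi(M)$.

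We have shown that the image of $\Phi(M)$ in $H^*(A)\otimes E_0$ contains $\mu\otimes E_0$. By Lemma \ref{functorlemma},
\[
\dim E_0\ \leq\ \dim\Phi(M)\ \leq\ h(A)\sum_{p<r}\dim H^p_\fm(E).
\]
Substituting the values in Lemma \ref{bundlelemma} and cancelling $Q$ gives the result.
\end{proof}

It remains to choose a polynomial that is much larger at $0$ than at $1,\ldots,L$.

\begin{proposition}\label{keyprop}
Suppose that $r\geq1$, that $u_1,\ldots,u_r$ have order at most $w$, and that $L\geq r+w$ is an integer. Then
\[
\log h(A)\ \geq\ \frac{r^3}{5L^2}.
\]
\end{proposition}

\begin{proof}
Assume first that $r\geq3$. Let $1\leq t\leq r-2$ be an integer, put $k=r-2-t$, and let $C_k$ be the Chebyshev polynomial of degree $k$. Following \cite{KLS}, we place roots at the first $t$ integers and use $C_k$ on the rest of the interval:
\[
T(x)=\Bigl(1-\frac xL\Bigr)\,C_k\Bigl(\frac{L+t-2x}{L-t}\Bigr)\prod_{i=1}^t\Bigl(1-\frac xi\Bigr).
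\]
This polynomial satisfies the hypotheses of Proposition \ref{polyprop}. It vanishes at $1,\ldots,t$. For integers $x$ with $t<x\leq L$ the first two factors have absolute value at most $1$, so
\[
|T(x)|\leq\binom{x-1}{t}\leq\Bigl(\frac{eL}{t}\Bigr)^t.
\]
From $C_k(y)\geq\frac12(y+\sqrt{y^2-1})^k$ for $y\geq1$ we obtain
\[
T(0)\ \geq\ \frac12\left(\frac{\sqrt L+\sqrt t}{\sqrt L-\sqrt t}\right)^k\ \geq\ \frac12\,e^{2k\sqrt{t/L}}.
\]
Therefore
\begin{equation}\label{rough}
\log h(A)+\log(2L)\ \geq\ 2(r-2-t)\sqrt{t/L}-t\log(eL/t).
\end{equation}

We remove the lower order terms, and the assumption $r\geq3$, by taking tensor powers. The cdga $A^{\otimes m}$ has total Betti number $h(A)^m$. Its $mr$ cocycles coming from the $u_i$ have order at most $mw$, as one sees from the cocycle $z^{\otimes m}$ and the K\"unneth formula. Put $\rho=r/L$ and $\tau=\rho^4/16$. For large $m$ we can apply \eqref{rough} to $A^{\otimes m}$, with $mr$ and $mL$ in place of $r$ and $L$, and with $t=\lceil\tau mL\rceil$. Dividing by $mL$ and letting $m\to\infty$ gives
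\[
\frac{\log h(A)}{L}\ \geq\ 2(\rho-\tau)\sqrt\tau-\tau\log(e/\tau).
\]
The function $y^{1/4}\log(e/y)$ has maximum value $4e^{-3/4}<2$, so
\begin{equation}\label{entropy}
y\log(e/y)\leq 2y^{3/4}\qquad(y>0).
\end{equation}
Since $\tau\leq\rho/16$, we conclude that
\[
\frac{\log h(A)}{L}\ \geq\ \frac{15}{32}\rho^3-\frac14\rho^3\ \geq\ \frac{\rho^3}{5}.\qedhere
\]
\end{proof}

\section{Lower bounds for the total Betti number}\label{mainsec}

\subsection{Warmup: three-step algebras}\label{warmupsec}
Let $\fn$ be three-step of dimension $n$, so that $\fb=[\fn,\fn]$ is abelian. Write $r=\alpha n$ for the codimension of $\fb$. We are in situation (L), with $r+w=r+3(n-r)\leq3n$. Proposition \ref{keyprop} gives
\[
\log h(\fn)\geq\frac{\alpha^3n}{45},
\]
which is at least $n/23040$ if $\alpha\geq1/8$. Proposition \ref{descentprop} gives $2^{n-r}\leq\binom{3n}{r}h(\fn)$, and hence
\[
\log h(\fn)\geq\bigl((1-\alpha)\log2-\alpha\log(3e/\alpha)\bigr)\,n.
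\]
The coefficient of $n$ is decreasing in $\alpha$ and exceeds $0.08$ at $\alpha=1/8$. So in all cases $h(\fn)\geq e^{n/25000}$.

\subsection{The case of arbitrary nilpotent Lie algebras}
In general we apply the same alternative along the whole derived series. If $h(\fn)$ is small, then the first abelian quotient is small, so the derived algebra again has small total Betti number, and so on. The following lemma does the bookkeeping.

\begin{lemma}\label{iterlemma}
Let $r_0,\ldots,r_{\ell-1}$ be nonnegative integers with sum $n\geq1$, and let $L\geq n$ be an integer. Suppose that $h_0,\ldots,h_{\ell-1}$ are positive numbers with
\[
\log h_i\geq\frac{r_i^3}{5L^2}\quad(0\leq i<\ell)\qquad\mbox{and}\qquad h_{i+1}\leq\binom{L}{r_i}h_i\quad(0\leq i<\ell-1).
\]
Then
\[
\log h_0\ \geq\ n\Bigl(\frac{n}{4\ell L}\Bigr)^{4^\ell}.
\]
\end{lemma}

\begin{proof}
Put $\rho_i=r_i/L$ and $\lambda_i=\min\{1,L^{-1}\log h_i\}$. The first hypothesis gives $\rho_i^3\leq5\lambda_i$. By \eqref{entropy} we have $\log\binom{L}{r_i}\leq2L\rho_i^{3/4}$, so the second gives
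\[
\lambda_{i+1}\ \leq\ \lambda_i+2(5\lambda_i)^{1/4}\ \leq\ 4\lambda_i^{1/4}.
\]
Since $4\cdot7^{1/4}<7$, this implies $\lambda_{i+1}/7\leq(\lambda_i/7)^{1/4}$. Hence for each $i<\ell$,
\[
\lambda_0\ \geq\ \Bigl(\frac{\lambda_i}{7}\Bigr)^{4^i}\ \geq\ \Bigl(\frac{\rho_i^3}{35}\Bigr)^{4^i}\ \geq\ \Bigl(\frac{\rho_i}{4}\Bigr)^{4^\ell}.
\]
Choose $i$ with $r_i\geq n/\ell$, and use $\log h_0\geq L\lambda_0\geq n\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\fn=\fa_0\supset\fa_1\supset\cdots\supset\fa_\ell=0$ be the derived series, and put
\[
r_i=\dim\fa_i/\fa_{i+1},\qquad h_i=h(\fa_i),\qquad L=sn.
\]
Each $\fa_i$ is $s$-step, so it falls under situation (L) with $w=s\dim\fa_{i+1}$, and $r_i+w\leq L$. Propositions \ref{descentprop} and \ref{keyprop} verify the hypotheses of Lemma \ref{iterlemma}, which gives the first statement. The second follows because $4\ell s\leq(2s)^2$ and $4^\ell\leq4s^2$.
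\end{proof}

\subsection{The case of elliptic spaces}
We now take $\F=\Q$. Let $(\Lambda V,d)$ be a minimal Sullivan algebra with $V=V^{\geq2}$ finite dimensional; it is called {\it elliptic} if its cohomology is finite dimensional. We need two results of Halperin, for which see \cite[\S32]{FHT}.

\begin{itemize}
\item $(\Lambda V,d)$ is elliptic if and only if the quotient of $\Lambda V$ by the ideal generated by $V^{\rm odd}$ and $dV^{\rm odd}$ is finite dimensional. In particular, the quotient of an elliptic algebra by the ideal generated by some closed generators is again elliptic.
\item If $(\Lambda V,d)$ is elliptic, its formal dimension (the top degree of its cohomology) is $\sum|u|-\sum(|v|-1)$, where $u$ and $v$ run over homogeneous bases of $V^{\rm odd}$ and $V^{\rm even}$ respectively.
\end{itemize}

Closed generators of odd degree are covered by the preceding sections. Those of even degree can be treated by a count in the style of Golod and Shafarevich.

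\begin{lemma}\label{evenlemma}
Let $A=(\Lambda V,d)$ be elliptic, let $v_1,\ldots,v_r\in V$ be linearly independent cocycles of even degree, $r\geq1$, and put $B=A/(v_1,\ldots,v_r)$. If $L\geq3\dim V$ is an integer, then
\[
\log h(A)\geq\frac{r^3}{5L^2}\qquad\mbox{and}\qquad h(B)\leq\binom Lr h(A).
\]
\end{lemma}

\begin{proof}
The $v_i$ form a regular sequence of cocycles, and dividing by one of them at most doubles the total Betti number, by the long exact sequence. So $h(B)\leq2^rh(A)\leq\binom Lrh(A)$.

Extend the $v_i$ to a homogeneous basis of $V$, and map $A$ to $S=\Q[v_1,\ldots,v_r]$ by sending the other basis elements to zero. Let $f_1,\ldots,f_k\in S$ be the images of the differentials of the odd basis elements, so that $k\leq L$. The induced map from $A$ to $\bar S=S/(f_1,\ldots,f_k)$ is a morphism of cdgas when $\bar S$ has the zero differential. It is surjective on cohomology, since the $v_i$ are cocycles. Thus $\dim\bar S\leq h(A)$.

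The ring $S$ is spanned by the products $f^\beta b$, where $f^\beta$ is a monomial in the $f_j$ and $b$ runs over homogeneous lifts of a basis of $\bar S$. By minimality each $f_j$ lies in $(v_1,\ldots,v_r)^2$. Working modulo $(v_1,\ldots,v_r)^{t+1}$, we find
\[
\binom{r+t}{t}\ \leq\ h(A)\cdot\#\{\beta\in\Z_{\geq0}^k:2|\beta|\leq t\}.
\]
Multiplying by $y^t$ and summing over $t$ gives $(1-y)^{-r}\leq h(A)(1-y^2)^{-k}$ for $0<y<1$. For $y\leq1/2$ it follows that $\log h(A)\geq ry-\frac43Ly^2$. Taking $y=r/2L$ we get $\log h(A)\geq r^2/6L$, which is at least $r^3/5L^2$ because $r\leq L/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ellthm}]
We may assume $n\geq1$. Let $(\Lambda V,d)$ be the minimal model of $X$. Then $\dim V=n$, and every generator $v$ satisfies $a\leq|v|-1\leq sa$. For $0\leq j\leq\lfloor\log_2s\rfloor$, consider the generators with
\[
2^ja\leq|v|-1<2^{j+1}a.
\]
Let $V_{2j}$ be the span of the even ones and $V_{2j+1}$ the span of the odd ones. Thus $V=V_0\oplus\cdots\oplus V_{\ell-1}$, where $\ell=2+2\lfloor\log_2s\rfloor$.

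Set $A_0=\Lambda V$ and $A_{i+1}=A_i/(V_i)$. To see that this defines a sequence of cdgas, suppose that $A_i$ has been defined and that $i$ is $2j$ or $2j+1$. Every decomposable element of $A_i$ has degree at least $2^{j+1}a+2$, while $dV_i$ lies in degrees at most $2^{j+1}a+1$. So $V_i$ consists of cocycles in $A_i$, as required. By the facts recalled above each $A_i$ is elliptic, of formal dimension at most $n(sa+1)\leq a(s+1)n$.

Put $r_i=\dim V_i$, $h_i=h(A_i)$ and $L=(s+2)n$. We check the hypotheses of Lemma \ref{iterlemma}; they are trivial for those $i$ with $r_i=0$. If $i$ is odd, then $A_i$ and a basis of $V_i$ fall under situation (E) with $w=(s+1)n$, and we apply Propositions \ref{descentprop} and \ref{keyprop}. If $i$ is even we apply Lemma \ref{evenlemma}. Therefore
\[
\log h(X)\ \geq\ \frac{n}{(4\ell(s+2))^{4^\ell}}.
\]
Finally $\ell\leq2s$, $s+2\leq3s$ and $4^\ell\leq16s^4$, which gives the stated bound.
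\end{proof}

\end{document}
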